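\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator\Capa{cap}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\supp{supp}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Three-dimensional cones with entire cubic differential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The complete hyperbolic affine sphere asymptotic to a proper convex cone in $\R^3$ is conformally either the disc or the plane. In the second case its cubic differential is an entire function, and we call the cone entire. We characterize the entire cones by a variational condition on the curvature measure of the boundary, and we determine which curvature can occur. The curvature of an entire cone is concentrated on a set of zero capacity for the kernel $\log\frac1t/\log\log\frac1t$. Conversely, every non-atomic measure concentrated on such a set is equivalent to the non-atomic part of the curvature of an entire cone. In particular, the section of an entire cone has no Dini-smooth boundary arcs other than segments, although it can be strictly convex and $C^1$. If the section can be approximated by $n$-gons with errors $\eps_n$ satisfying $\sum n^{-2}\log\log(1/\eps_n)=\infty$, then the cone is entire, and this condition is sharp. For a class of infinite polygons inscribed in a conic, the question is equivalent to the classical type problem of conformal welding.
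\end{abstract}

\section{Introduction}

In this work we study which convex cones in $\R^3$ correspond to entire functions. The theory of affine spheres encodes a cone by a holomorphic cubic differential on the plane or on the disc. Dumas and Wolf \cite{DW} showed that the polynomials correspond to the polyhedral cones, and Hildebrand \cite{Hil} found the cone of the exponential function as part of his classification of the self-associated cones. Here we consider arbitrary cones and arbitrary entire functions.

Our main result, Theorem \ref{thm:curv}, describes exactly, up to atoms and equivalence of measures, the boundary curvature that the cone of an entire function can have. The answer is governed by a capacity which differs from the logarithmic one by an iterated logarithm.

\subsection{Background}

By a cone we mean a closed convex cone $K\subset\R^3$ which has interior points and contains no line. There is a unique complete hyperbolic affine sphere with mean curvature $-1$ asymptotic to $\partial K$ \cite{Cal,CY77,CY86}. In a global isothermal coordinate $z\in M$, where $M$ is the plane $\mathbb C$ or the unit disc $\mathbb D$, it is described by its affine metric $h=e^u|dz|^2$ and its holomorphic cubic differential $U\,dz^3$. These satisfy Wang's equation \cite{Wang}
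\[ e^u=\tfrac12\Delta u+2|U|^2e^{-2u}. \]
The curvature of $h$ is non-positive \cite{Cal}, which means that
\begin{equation}\label{eq:Ubound}
2|U|^2\le e^{3u}.
\end{equation}
Every non-zero entire function $U$ arises from a cone, which is unique up to linear isomorphism \cite{QLi}.

\begin{definition}
We call the cone $K$ \emph{entire} if $M=\mathbb C$.
\end{definition}

This is the case usually called conformally parabolic. We avoid that word for cones because it has another meaning in \cite{Hil}. The dual cone $K^*$ and the cones associated to $K$ have the same affine metric as $K$ \cite[Section 1.1]{Hil}, so they are entire if $K$ is.

To describe $K$ in terms of $(M,U)$, and conversely, is the first of the three questions listed in \cite[Section 1.1]{Hil}, and the only one of them which is still open. The same program motivates \cite{DW}. Its most basic part is to decide from $K$ whether $M$ is the plane or the disc. The answer is known for several classes of cones. Polyhedral cones are entire \cite{DW}. Cones with Gromov hyperbolic Hilbert metric are not, and they correspond to the differentials on $\mathbb D$ which are bounded in the Poincar\'e metric \cite{BH14}. Meromorphic differentials on punctured surfaces are treated in \cite{Nie}. The entire self-associated cones are the cones over the regular polygons, with $U=z^n$, and the closed convex conic hull of the vectors $(n^2,n,1)$, $n\in\mathbb Z$, with $U=e^z$ \cite{Hil}. We are not aware of an earlier criterion for general cones.

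Besides \eqref{eq:Ubound} and the invariance under duality, we need only one property of affine spheres. It is due to Benoist and Hulin \cite[Proposition 3.4]{BH13}. We identify the affine sphere with an open affine section $\Omega$ of $K$ by radial projection.

\begin{fact}\label{fact:BH}
The ratio of the affine norm and the Hilbert norm of a non-zero tangent vector of $\Omega$ lies between two positive absolute constants.
\end{fact}

Several ideas used below have precedents. Berck, Bernig, and Vernicos \cite{BBV} and Vernicos \cite{Ver} related the growth of spheres in a Hilbert geometry to the boundary curvature and to approximation by polygons. Proving transience by a flow of finite energy is the Kelvin--Nevanlinna--Royden criterion \cite{LS}, and dyadic potentials are the standard tool for capacities on trees \cite{Lyo}. Collin and Rosenberg \cite{CR} refined ideal polygons step by step to obtain a harmonic diffeomorphism from $\mathbb C$ onto the hyperbolic plane, and our construction has the same general plan. The use of a singular change of the boundary parameter to make a Dirichlet integral small is familiar from the Bohr--P\'al theorem \cite{Leb} and from Bishop's log-singular weldings \cite{Bis}. The type problem for weldings is classical, see \cite{Oik}.

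\subsection{Outline}

In Section \ref{sec:model} we deduce from Fact \ref{fact:BH} that the affine sphere, outside a compact set, is bi-Lipschitz to a half-cylinder with a metric built from the curvature measure $\kappa$ of the boundary. This gives a necessary and sufficient condition for $K$ to be entire.

\medskip

In Section \ref{sec:obstruction} we show that the curvature of an entire cone is very singular. At a typical point of a thinly supported measure the boundary resembles a corner at most scales. At distance $r$ from the center this produces a nearly flat channel of width about $\log r$, and we spread a flow across these channels. The width is the source of the iterated logarithm in the kernel.

\medskip

In Section \ref{sec:poly} we describe the conformal geometry near polygonal boundary pieces and relate infinite polygons to weldings.

\medskip

In Section \ref{sec:construction} we prove the converse to the result of Section \ref{sec:obstruction}. We first add a smooth curvature density which narrows all channels to width $O(\log r)$. We then replace this density by many small corners, spaced so that a test function can be cut off at small cost.

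\medskip

In Section \ref{sec:approx} we treat cones which are well approximated by polyhedral ones. In Section \ref{sec:results} we state the resulting theorems, and in Section \ref{sec:open} we list what remains open.

\medskip

Throughout, $\T=\R/2\pi\mathbb Z$. Measures are finite and nonnegative, and measures and functions on $\T$ are also regarded as periodic ones on $\R$. For $x,y\in\T$ we write $|x-y|$ for their distance, and $I(x,\delta)=(x-\delta,x+\delta)$. The letters $c,C$ denote positive constants which may depend on the cone or measure at hand, and $a\asymp b$ means $ca\le b\le Ca$.

\section{A model for the affine metric}\label{sec:model}

In this section we express the conformal type of the affine sphere in terms of $\partial K$.

\subsection{The curvature measure}

We identify $\R^3$ with $\mathbb C\times\R$ in any way such that $K=\{(\zeta,t)\,|\,t\ge p(\zeta)\}$, where $p$ is the gauge function of a bounded open convex set $\Omega\ni0$. We call $\Omega$ the \emph{section} of $K$. Write $p(x)=p(e^{ix})$ for $x\in\T$. The \emph{curvature measure} of $K$ is
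\[ \kappa=p''+p. \]
The outer normal of $\Omega$ at the boundary point in direction $x$ has argument $x+\arctan(p'/p)$. Hence $\kappa$ measures the turning of the tangent, up to a density bounded away from $0$ and $\infty$. Its atoms correspond to corners, and the gaps of its support to edges. For $0<\delta\le\pi/2$ we have
\begin{equation}\label{eq:second}
p(x+\delta)+p(x-\delta)-2p(x)\cos\delta=\int_{I(x,\delta)}\sin(\delta-|y-x|)\,d\kappa(y).
\end{equation}
The measure $\kappa$ is the surface area measure of the polar body of $\Omega$. By Minkowski's existence theorem, a measure is the curvature measure of a cone if and only if it charges every open half-circle and $\int e^{ix}d\kappa=0$.

Let now $\kappa$ be any non-zero measure on $\T$. Put
\[ D(x,\delta)=\int_\R(\delta-|y-x|)_+\,d\kappa(y). \]
This function is convex in $\delta$, vanishes at $\delta=0$, and is unbounded. For $r\in\R$ we may therefore define $\ell=\ell(x,r)>0$ by
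\begin{equation}\label{eq:ell}
D(x,\ell)=e^{-r}.
\end{equation}

\begin{lemma}\label{lem:ell}
The function $\ell$ has the following properties.
\begin{itemize}
\item[(a)] $|\ell(x,r)-\ell(x',r)|\le|x-x'|$, and $e^{-s}\ell(x,r)\le\ell(x,r+s)\le\ell(x,r)$ for $s\ge0$.
\item[(b)] If $C^{-1}\kappa\le\kappa'\le C\kappa$, then the function $\ell'$ of $\kappa'$ satisfies $C^{-1}\ell\le\ell'\le C\ell$.
\item[(c)] If $\kappa_N\to\kappa$ weakly, then $\ell_N\to\ell$ locally uniformly.
\end{itemize}
\end{lemma}

\begin{proof}
The first assertion of (a) follows from $D(x',\delta+|x-x'|)\ge D(x,\delta)$. The second one and (b) follow from $D(x,\lambda\delta)\le\lambda D(x,\delta)$ for $0\le\lambda\le1$. In (c) the functions $D$, and hence the functions $\ell$, converge pointwise. By (a) the convergence is locally uniform.
\end{proof}

\subsection{The capacity}

We equip $\T\times\R$ with the metric
\[ g_\kappa=dr^2+\ell^{-2}dx^2. \]
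Thus $|\nabla f|^2=f_r^2+\ell^2f_x^2$, and the area element is $dx\,dr/\ell$. Define
\[ \E_\kappa(f)=\int_0^\infty\!\!\int_\T\big(\ell f_x^2+\ell^{-1}f_r^2\big)\,dx\,dr,\qquad \Capa(\kappa)=\inf_f\E_\kappa(f). \]
The infimum is over the \emph{admissible} functions, which are the compactly supported Lipschitz functions on $\T\times[0,\infty)$ equal to $1$ at $r=0$. By Lemma \ref{lem:ell}, the condition $\Capa(\kappa)=0$ is not affected by a density bounded away from $0$ and $\infty$, and $\Capa$ is upper semi-continuous in the weak topology.

\begin{prop}\label{prop:model}
Let $\kappa$ be the curvature measure of $K$. The map $(x,r)\mapsto e^{ix}/(p(x)+e^{-r})$ is bi-Lipschitz from $(\T\times[0,\infty),g_\kappa)$ onto the complement of a relatively compact disc in $(\Omega,h)$. Consequently $K$ is entire if and only if $\Capa(\kappa)=0$.
\end{prop}

\begin{proof}
The map is bi-Lipschitz with respect to the Euclidean metric in the variables $(x,e^{-r})$, so it suffices to consider large $r$. Its value at $(x,r)$ represents the ray through $P=(e^{ix},p(x)+e^{-r})$. For $V\in\R^3$ let $|V|_P$ be the maximum of $|\lambda(V)|/\lambda(P)$, and $\|V\|_P$ the oscillation of $\lambda(V)/\lambda(P)$, over the non-zero $\lambda\in K^*$. The unit ball of $|\cdot|_P$ is $\{V\,|\,P\pm V\in K\}$, and $\|V\|_P$ is twice the Hilbert norm. Since the coordinate $t$ belongs to $K^*$, we have
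\[ \tfrac12\|V\|_P\le|V|_P\le\|V\|_P+|t(V)|/t(P). \]

Suppose that $p'(x)$ exists. The tangent vector with $dx=a$, $d(e^{-r})=b$ is mapped to $V=(aie^{ix},ap'(x)+b)$. The Hilbert norm of a bounded domain dominates a multiple of the Euclidean norm. Hence $|t(V)|/t(P)\le C(|a|+|b|)\le C\|V\|_P$, and $\|V\|_P\asymp|V|_P$.

Put $G(a)=p(e^{ix}(1+ia))-p(x)-ap'(x)$. This function is convex and nonnegative, and $P\pm V\in K$ if and only if $G(\pm a)\le e^{-r}\pm b$. These two inequalities imply $|b|\le e^{-r}$ and $G(a)+G(-a)\le2e^{-r}$. They hold whenever $|b|\le e^{-r}/2$ and $G(a)+G(-a)\le e^{-r}/2$.

Since $\kappa$ charges every open half-circle, there is $\delta_0<\pi/2$ with $\min_xD(x,\delta_0)>0$. For large $r$ we then have $\ell\le\delta_0$, and \eqref{eq:second} gives
\[ G(\tan\ell)+G(-\tan\ell)\asymp D(x,\ell)=e^{-r}. \]
By convexity of $G$ it follows that $|V|_P\asymp|a|/\ell+e^r|b|$, which is comparable to the $g_\kappa$-length of the tangent vector. Fact \ref{fact:BH} now yields the first assertion.

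A simply connected non-compact Riemann surface is the plane if and only if there are compactly supported functions with arbitrarily small Dirichlet integral which equal $1$ on a given closed disc. This proves the second assertion.
\end{proof}

We shall use the following two standard tests. Let $L(r)=\int_\T dx/\ell(x,r)$. The admissible function which vanishes for $r\ge R$, and on $[0,R]$ depends on $r$ only and has derivative proportional to $1/L$, has energy
\begin{equation}\label{eq:radial}
\Big(\int_0^R\frac{dr}{L(r)}\Big)^{-1}.
\end{equation}
Hence $\Capa(\kappa)=0$ if $\int^\infty dr/L=\infty$. The second test goes in the opposite direction.

\begin{lemma}\label{lem:flow}
Let $\Theta_x(y,r)$, for $x,y\in\R$ and $r\ge r_0 \ge 0$, be continuous and locally Lipschitz in $(y,r)$, uniformly in $x$. Suppose that $\Theta_{x+2\pi}(y+2\pi,r)=\Theta_x(y,r)$, and that $\Theta_x=0$ for $y\le x$ and $\Theta_x=1$ for $y\ge x+C$. Let $\lambda$ be a non-zero measure on $\T$. If $\int_\R|\nabla\Theta_x|\,d\lambda(x)$ is square integrable on $(\T\times[r_0,\infty),g_\kappa)$, then $\Capa(\kappa)>0$.
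\end{lemma}

\begin{proof}
Put $\Psi=\int_\R(\Theta_x-1_{x<0})\,d\lambda(x)$, and extend $\Psi$ to $0\le r\le r_0$ independently of $r$. Then $\Psi(y+2\pi,r)=\Psi(y,r)+\lambda(\T)$, and $d\Psi$ is a square integrable closed form on the half-cylinder. For admissible $f$, Stokes' theorem gives $|\int df\wedge d\Psi|=\lambda(\T)$. Hence $\lambda(\T)^2\le\E_\kappa(f)\,\E_\kappa(\Psi)$.
\end{proof}

The type of the cone is thus determined by $\kappa$ through the explicit equation \eqref{eq:ell}. From now on we work with the model only.

\section{The curvature of an entire cone}\label{sec:obstruction}

In this section we show that $\Capa(\kappa)=0$ forces $\kappa$ to be concentrated on a very small set.

\begin{definition}
Let
\[ k(t)=\frac{\log(1/t)}{\log\log(1/t)}\quad\text{for }0<t\le e^{-e}, \]
let $k(t)=e$ for larger $t$, and let $k(0)=\infty$. The potential of a measure $\lambda$ on $\T$ is $k*\lambda(x)=\int_\T k(|x-y|)\,d\lambda(y)$. A Borel set is \emph{$k$-polar} if no non-zero measure $\lambda$ concentrated on it has finite $k$-energy $\int k*\lambda\,d\lambda$.
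\end{definition}

\begin{lemma}\label{lem:polar}
For every measure $\kappa$ the set $\{k*\kappa=\infty\}$ is $k$-polar.
\end{lemma}

\begin{proof}
Otherwise, by restricting a measure of finite $k$-energy, we find $\lambda\neq0$ on a compact subset $S$ of this set with $k*\lambda\le C$ on $S$. The shortest arc from a point $x$ to any point of $S$ passes through one of the two neighbours of $x$ in $S$. Since $k$ is non-increasing, $k*\lambda\le2C$ on $\T$. Then $\int k*\kappa\,d\lambda=\int k*\lambda\,d\kappa<\infty$, a contradiction.
\end{proof}

Fix $\kappa\ne0$ and define
\[ m_x(\rho)=e^{-\rho}/\ell(x,\rho). \]
By Lemma \ref{lem:ell} this function of $\rho$ is locally Lipschitz and non-increasing, and $m_x(\rho+s)\ge e^{-s}m_x(\rho)$ for $s\ge0$.

\begin{lemma}\label{lem:m}
With $\ell=\ell(x,\rho)$ we have
\begin{align}
\kappa([x-\ell/3,x+\ell/3])&\le\tfrac32m_x(\rho),\label{eq:m1}\\
m_x(\rho)&\le e^{-\rho/2}+\kappa(I(x,e^{-\rho/2})),\label{eq:m2}\\
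e^\rho\int_{I(x,\ell/2)}|y-x|\,d\kappa(y)&\le2|m_x'(\rho)|/m_x(\rho)\quad\text{for almost all }\rho.\label{eq:m3}
\end{align}
\end{lemma}

\begin{proof}
Write $D=D(x,\ell)=e^{-\rho}$, so that $m_x=D/\ell$. Then \eqref{eq:m1} is immediate. If $\ell\ge e^{-\rho/2}$, then $m_x\le e^{-\rho/2}$. Otherwise we use $m_x\le\kappa(I(x,\ell))$. This proves \eqref{eq:m2}.

Let $\Gamma=\int_{I(x,\ell)}|y-x|\,d\kappa(y)$, so that $\ell\,\kappa(I(x,\ell))=D+\Gamma$. Differentiating \eqref{eq:ell} we get $\partial_\rho\ell/\ell=-D/(D+\Gamma)$ almost everywhere, and hence $|m_x'|/m_x=\Gamma/(D+\Gamma)$. The integral in \eqref{eq:m3} is at most $\min(D,\Gamma)\le2D\Gamma/(D+\Gamma)$.
\end{proof}

We now define the functions to which Lemma \ref{lem:flow} will be applied. For $\rho\ge\rho_0=e^4$ put
\[ w=\tfrac14\log\rho,\qquad r=\rho+w,\qquad a=\tfrac14\ell(x,\rho). \]
Note that $w\ge1$ and $1\le dr/d\rho\le2$. Set
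\[ \Theta_x(x+v,r)=\begin{cases}0,&v\le e^{-w}a,\\ 1+w^{-1}\log(v/a),&e^{-w}a\le v\le a,\\ 1,&v\ge a,\end{cases} \]
and let $e_x(\rho)=\int_\R|\nabla\Theta_x(y,r)|^2\,dy/\ell(y,r)$ be its energy at level $r$.

\begin{lemma}\label{lem:step}
There is a constant $C$, independent of $x$, such that
\[ \int_{\rho_0}^\infty m_x(\rho)e_x(\rho)\,d\rho\le C\,k*\kappa(x). \]
\end{lemma}

\begin{proof}
Write $m=m_x$. Where $\Theta_x$ is not constant we have $\partial_v\Theta_x=1/(wv)$ and $|\partial_r\Theta_x|\le2/w$, because $|\partial_\rho\log a|\le1$ and $w'\le1$. Thus
\[ e_x(\rho)\le\frac4{w^2}\int_{e^{-w}a}^a\Big(\frac{\ell(x+v,r)}{v^2}+\frac1{\ell(x+v,r)}\Big)dv. \]
Since $\ell(x+v,r)\le v+\ell(x,r)$, the integral of the first term is at most
\[ w+\frac{e^w\ell(x,r)}a=w+4\frac{m(\rho)}{m(r)}\le w+4+4e^w\,\frac{m(\rho)-m(r)}{m(\rho)}. \]
For the second term, either $\ell(x+v,r)\ge v/2$, or \eqref{eq:ell} gives $e^{-r}\le\ell(x+v,r)\,\kappa(I(x+v,v/2))$. Therefore
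\[ \frac1{\ell(x+v,r)}\le\frac2v+e^r\kappa(I(x+v,v/2)). \]
A point $y>x$ lies in $I(x+v,v/2)$ for an interval of values $v$ of length $\frac43(y-x)$. If $v\le a$, this requires $y-x<\ell(x,\rho)/2$. By \eqref{eq:m3}, the integral of the second term is hence at most $2w+\frac83e^w|m'(\rho)|/m(\rho)$. Altogether,
\[ m(\rho)e_x(\rho)\le C\Big(\frac{m(\rho)}{\log\rho}+\rho^{1/4}\big(m(\rho)-m(\rho+w)+|m'(\rho)|\big)\Big). \]

Write $m(\rho)-m(\rho+w)$ as an integral of $|m'|$ and use Fubini's theorem together with $w\le\rho^{1/4}$. The integral over $[\rho_0,\infty)$ of the term with the factor $\rho^{1/4}$ is then at most
\[ 2\int_{\rho_0}^\infty\rho^{1/2}|m'|\,d\rho\le2\rho_0^{1/2}m(\rho_0)+\int_{\rho_0}^\infty\rho^{-1/2}m\,d\rho\le C+C\int_{\rho_0}^\infty\frac{m}{\log\rho}\,d\rho. \]
Finally, \eqref{eq:m2} yields
\[ \int_{\rho_0}^\infty\frac{m}{\log\rho}\,d\rho\le C+\int_\T\int_{\rho_0\le\rho\le2\log(1/|x-y|)}\frac{d\rho}{\log\rho}\,d\kappa(y)\le C+C\,k*\kappa(x). \]
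The additive constants can be absorbed because $k*\kappa\ge e\kappa(\T)$.
\end{proof}

\begin{prop}\label{prop:necessary}
If $\Capa(\kappa)=0$, then $k*\kappa=\infty$ $\kappa$-almost everywhere. In particular, $\kappa$ is concentrated on a $k$-polar set.
\end{prop}

\begin{proof}
Suppose that $k*\kappa$ is bounded on a Borel set $S$ with $\kappa(S)>0$, and let $\lambda=\kappa|_S$. Fix a point $(y,r)$, and let $X$ be the set of $x \in \R$ with $0<y-x\le\ell(x,\rho)/4$. Only these $x$ contribute to $\int|\nabla\Theta_x(y,r)|\,d\lambda(x)$. For $x,x'\in X$, Lemma \ref{lem:ell} gives
\[ |x-x'|\le\tfrac14\max(\ell(x,\rho),\ell(x',\rho))\le\tfrac14(\ell(x,\rho)+|x-x'|), \]
so $|x-x'|\le\ell(x,\rho)/3$. By \eqref{eq:m1} we get $\lambda(X)\le\frac32m_x(\rho)$ for every $x\in X$. The Cauchy--Schwarz inequality now yields
\[ \Big(\int|\nabla\Theta_x|\,d\lambda(x)\Big)^2\le\frac32\int m_x(\rho)|\nabla\Theta_x|^2\,d\lambda(x). \]
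The integral of the right-hand side over the half-cylinder is at most $3\int_S\int_{\rho_0}^\infty m_xe_x\,d\rho\,d\kappa(x)$, which is finite by Lemma \ref{lem:step}. By Lemma \ref{lem:flow} we obtain $\Capa(\kappa)>0$. The last assertion follows from Lemma \ref{lem:polar}.
\end{proof}

To prove the converse we first need to understand the model near polygonal parts of the boundary.

\section{Polygonal boundary pieces}\label{sec:poly}

In this section we show that beyond a certain depth a chain of corners looks conformally like a Euclidean half-plane, with one unit of boundary length per corner. We call a locally bi-Lipschitz homeomorphism \emph{quasiconformal} if its dilatation is bounded. Such a map changes Dirichlet integrals by a bounded factor.

Let $\|\xi\|=\dist(\xi,\mathbb Z)$, and equip $\R\times[0,\infty)$ with the metric
\[ g_0=ds^2+(\|\xi\|+e^{-s})^{-2}d\xi^2. \]

\begin{lemma}\label{lem:Q}
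There is a quasiconformal map $Q$ from $(\R\times[0,\infty),g_0)$ onto the closed Euclidean upper half-plane which is the identity on the boundary, commutes with integer translations, and preserves each strip $[n,n+1]\times[0,\infty)$.
\end{lemma}

\begin{proof}
For $0\le\xi\le\frac12$ put $Q=(\iota,\log(1+s))$, where
\[ \iota=\frac{\log(1+\xi(e^s-1))}{2\log(1+\frac12(e^s-1))}, \]
and extend by reflection in the lines $\xi\in\frac12\mathbb Z$. For $0\le s\le1$ this is a diffeomorphism of compact rectangles, with $\iota(\xi,0)=\xi$. For $s\ge1$ the denominator is comparable to $s$, and the $s$-derivatives of both logarithms lie in $[0,1]$. Hence $(\xi+e^{-s})\iota_\xi\asymp1/s$ and $|\iota_s|\le C/s$. In an orthonormal frame the differential of $Q$ is thus triangular, with diagonal entries comparable to $1/s$ and off-diagonal entry $O(1/s)$.
\end{proof}

\begin{lemma}\label{lem:corners}
Let $x(\xi)$ and $\varrho(\xi)$ be locally Lipschitz functions on an interval. Suppose that on the range of $x$ the measure $\kappa$ consists of atoms of mass $\nu_n$ at the points $x_n=x(n)$. Suppose further that there are numbers $d_n>0$ and $C_0$ such that
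\[ C_0^{-1}\le\frac{x'(\xi)}{d_n}\le C_0\ \text{ for }|\xi-n|\le1,\qquad C_0^{-1}\le\nu_nd_ne^{\varrho(n)}\le C_0,\qquad|\varrho'|\le C_0. \]
Then, for $\xi$ at distance at least $2$ from the ends of the interval, the map $(\xi,s)\mapsto(x(\xi),\varrho(\xi)+s)$, $s\ge0$, takes $g_0$ to a metric comparable to $g_\kappa$. The constants depend on $C_0$ only.
\end{lemma}

\begin{proof}
Let $n$ be an integer nearest to $\xi$, and let $(x,r)$ be the image point. Then
\[ |x-x_n|+e^{-r}/\nu_n\asymp d_n(\|\xi\|+e^{-s}). \]
The left-hand side is an upper bound for $\ell(x,r)$. It equals $\ell(x,r)$ unless $\ell(x,r)$ exceeds the distance from $x$ to the rest of the support, which is at least $cd_n$. In both cases $\ell\asymp d_n(\|\xi\|+e^{-s})$, and so $|dx|/\ell\asymp|d\xi|/(\|\xi\|+e^{-s})$. It remains to note that $dr=ds+\varrho'd\xi$ and $\|\xi\|+e^{-s}\le2$.
\end{proof}

As a first application, let $(y_n)_{n\in\mathbb Z}$ be an increasing sequence with
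\begin{equation}\label{eq:gaps}
\lim_{n\to\pm\infty}y_n=\pm\infty,\qquad y_{n+1}-y_n\asymp y_n-y_{n-1},
\end{equation}
and let $K_y$ be the closed convex conic hull of the vectors $(y_n^2,y_n,1)$. Choose a locally Lipschitz function $\phi:\R\to\R$ with $\phi(n)=y_n$ and $\phi'\asymp y_{n+1}-y_n$ on $[n,n+1]$. Let $X_\phi$ be the surface obtained by welding each boundary point $\xi$ of the lower half-plane to the boundary point $\phi(\xi)$ of the upper half-plane. The welding is \emph{parabolic} if there are compactly supported Lipschitz functions on $X_\phi$ which equal $1$ on a given disc and have arbitrarily small Dirichlet integral.

\begin{prop}\label{prop:weld}
The cone $K_y$ is entire if and only if the welding $X_\phi$ is parabolic.
\end{prop}

\begin{proof}
We may assume $y_0=0$. The linear map taking $(y^2,y,1)$ to $((1+iy)^2,1+y^2)$ turns $K_y$ into the cone over the polygon with vertices $e^{ix_n}$, where $x_n=x(n)$ and $x(\xi)=2\arctan\phi(\xi)$. Put $d_n=x_{n+1}-x_n$. By \eqref{eq:gaps} we have $1+y_{n+1}^2\asymp1+y_n^2$, and hence $x'(\xi)\asymp d_n$ for $|\xi-n|\le1$. The curvature measure consists of the atoms $\nu_n=\tan(d_{n-1}/2)+\tan(d_n/2)\asymp d_n$ at the points $x_n$.

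Let $\varrho$ be piecewise linear with $\varrho(n)=-2\log d_n$. By Lemmas \ref{lem:Q} and \ref{lem:corners}, the region $r\ge\varrho$ is quasiconformal to a half-plane, whose boundary is parametrized by $\xi$.

Define $d$ on $\T$ by $d(x(\xi))=e^{-\varrho(\xi)/2}$ and $d(\pi)=0$. This function is Lipschitz. With $\delta=e^{-r/2}$, the remaining region of $\T\times\R$ is $\delta\ge d(x)$. We claim that $\kappa(I(x,\delta))\asymp\delta$ for $\delta\ge Cd(x)$. Indeed, every $x_n\in I(x,\delta)$ has $d_n\le C\delta$, which gives the upper bound. Every gap $(x_n,x_{n+1})$ meeting $I(x,\delta)$ has an endpoint in this interval, which gives the lower bound.

It follows that $\ell\asymp\delta$ for $\delta\ge Cd(x)$, with a larger $C$, and by Lemma \ref{lem:ell}(a) also for $\delta\ge d(x)$. In this region $g_\kappa$ is therefore comparable to $(dx^2+d\delta^2)/\delta^2$, and $\exp(ix-\delta+d(x))$ maps it quasiconformally onto the closed unit disc without the points $0,-1$. We compose with the M\"obius transformation $e^{ix}\mapsto\tan(x/2)$. The boundary point with parameter $\xi$ then goes to $\phi(\xi)$.

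Thus the end $r\to+\infty$ of the model is quasiconformal to the end of $X_\phi$, and Proposition \ref{prop:model} applies.
\end{proof}

\begin{corollary}\label{cor:power}
Let $\alpha,\beta>0$, and let $y_n=n^\alpha$, $y_{-n}=-n^\beta$ for $n\ge0$. Then $K_y$ is entire if and only if $\alpha=\beta$.
\end{corollary}

\begin{proof}
Take $\phi(\xi)=\xi^\alpha$ for $\xi\ge1$ and $\phi(\xi)=-|\xi|^\beta$ for $\xi\le-1$. The type of this welding is classical, and we recall the argument. Denote the complex coordinates of the two half-planes by $\xi$ and $y$.

If $\alpha=\beta$, then $\log|\xi|$ and $\alpha^{-1}\log|y|$ define a proper continuous function $\sigma$ near the end. The function $\min(1,(2-\sigma/R)_+)$ has Dirichlet integral $O(1/R)$.

If $\alpha\ne\beta$, then $\log\log|\xi|$ and $\log\log|y|$ differ by the constants $\log\alpha$ and $\log\beta$ along the two seams. Their differentials define a square integrable closed form near the end, with period $\pm\log(\alpha/\beta)\neq0$. As in the proof of Lemma \ref{lem:flow}, the welding is not parabolic.
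\end{proof}

In the next section we use the freedom in the spacing of the corners in the opposite way, to lower the capacity.

\section{Construction of entire cones}\label{sec:construction}

In this section we show that the condition of Proposition \ref{prop:necessary} is the only restriction on the non-atomic curvature of an entire cone, up to equivalence of measures.

\subsection{Thin sets}

The dyadic arcs of generation $n$ are the half-open arcs $[j\delta_n,(j+1)\delta_n)$, where $\delta_n=2^{1-n}\pi$. Let $J_n(x)$ be the one containing $x$. We call a non-empty compact set $E\subset\T$ \emph{thin} if for some measure $\mu$ the series
\begin{equation}\label{eq:dyadic}
\sum_{n\ge3}\frac{\mu(J_n(x))}{\log n}
\end{equation}
diverges uniformly on $E$. Single points and finite unions of thin sets are thin.

\begin{lemma}\label{lem:thin}
A measure $\mu$ which is concentrated on a $k$-polar set is concentrated on a countable union of disjoint thin sets.
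\end{lemma}

\begin{proof}
Suppose that \eqref{eq:dyadic} is bounded on a set $S$ with $\mu(S)>0$, and put $\lambda=\mu|_S$. Then $\sum_n(\log n)^{-1}\sum_J\lambda(J)^2<\infty$, where $J$ runs through generation $n$. The pairs $(x,y)$ with $|x-y|\le\delta_n$ have $\lambda\otimes\lambda$-measure at most $3\sum_J\lambda(J)^2$. Moreover, $k(t)\le C+C\sum_{n\ge3,\ \delta_n\ge t}1/\log n$. Hence $\lambda$ has finite $k$-energy, a contradiction.

So \eqref{eq:dyadic} diverges $\mu$-almost everywhere. Egorov's theorem and inner regularity complete the proof.
\end{proof}

The next lemma provides a test function of small energy which vanishes near a thin set. It is not yet compactly supported.

\begin{lemma}\label{lem:wall}
Let $\kappa_0\ne0$ be supported on a thin set $E$, and let $\eps>0$. There are a function $W$ on $\T$ and a Lipschitz function $f_1$ on $\T\times[0,\infty)$ with the following properties.
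\begin{itemize}
\item[(a)] $W$ has a positive lower bound, is locally Lipschitz outside $E$, and has integral $\eps$.
\item[(b)] $f_1=1$ at $r=0$, and $\E_{\kappa_1}(f_1)\le\eps$, where $\kappa_1=\kappa_0+W\,dx$.
\item[(c)] For all large $r$ we have $f_1(x,r)=b(x)$, where $b\ge0$ vanishes on a neighbourhood of $E$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $\psi(t)=t^{-1}\log^{-2}(100/t)$ is decreasing and integrable on $(0,10]$, and $t\psi(t)$ is increasing. Put $W(x)=c_0\int\psi(|x-y|)\,d\kappa_0(y)$, with $c_0$ chosen such that (a) holds. In this proof $D$ and $\ell$ refer to $\kappa_1$.

We first show that
\begin{equation}\label{eq:doubling}
D(x,2\delta)\le C\log^2(20/\delta)\,D(x,\delta),\qquad0<\delta\le1.
\end{equation}
Let $\underline W=c_0\int\psi(|x-y|+\delta)\,d\kappa_0(y)$. Then $W\ge\underline W$ on $I(x,\delta)$, so $D(x,\delta)\ge\delta^2\underline W$. The part of $\kappa_0$ within distance $4\delta$ of $x$ has mass at most $C\underline W/\psi(5\delta)$. It contributes at most a constant times this mass to $\kappa_1$. The rest of $\kappa_0$ contributes at most $C\underline W$ to $W$ on $I(x,2\delta)$, because $\psi(t/2)\le C\psi(t+\delta)$ for $t\ge4\delta$. Hence $\kappa_1(I(x,2\delta))\le C\delta\log^2(20/\delta)\underline W$, and \eqref{eq:doubling} follows.

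By \eqref{eq:doubling}, for fixed $x$ and $j\ge3$ the set of $r$ with $\delta_j\le\ell(x,r)\le2\delta_j$ has length at most $C\log j$. Summing over $j\ge n$ we get
\begin{equation}\label{eq:logn}
\int_{\{r\,|\,\ell\le2\delta_n\}}(\ell/\delta_n)^{1/2}\,dr\le C\log n,\qquad n\ge3.
\end{equation}

Fix $n_0\ge3$ with $2\delta_{n_0}\le\min_x\ell(x,0)$, and let $\mu$ be the measure from the definition of thinness. For a dyadic arc $J$ of generation $n=n(J)\ge n_0$ put $q_J=\mu(J)/\log n$. Given $T>0$, let $\mathcal S$ be the family of those $J$ which meet $E$ and satisfy $\sum_{J'\supsetneq J}q_{J'}<T$, where only generations $\ge n_0$ are counted. This family is finite. The sum of $q_J$ over the arcs $J\in\mathcal S$ containing $x$ is at most $T+\mu(\T)$ for every $x$, and at least $T$ for $x\in E$. Integration against $\mu$ gives
\begin{equation}\label{eq:qsum}
\sum_{J\in\mathcal S}q_J^2\log n(J)=\sum_{J\in\mathcal S}q_J\mu(J)\le(T+\mu(\T))\mu(\T).
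\end{equation}

For $J$ of generation $n$ define
\[ \chi_J(x)=\big(1-\dist(x,J)/\delta_n\big)_+,\qquad\beta_J(x,r)=\chi_J(x)\min\big(1,(2-\ell(x,r)/\delta_n)_+\big), \]
and let $F=\frac2T\sum_{J\in\mathcal S}q_J\beta_J$. Denote by $Z_J$ the set where $\chi_J>0$ and $\ell\le2\delta_n$. By Lemma \ref{lem:ell}(a), almost everywhere $|\nabla\beta_J|\le3(\ell/\delta_n)1_{Z_J}$. A point lies in at most three sets $Z_J$ of each generation, so $\sum_J(\ell/\delta_{n(J)})^{1/2}1_{Z_J}\le C$. By the Cauchy--Schwarz inequality,
\[ |\nabla F|^2\le\frac C{T^2}\sum_{J\in\mathcal S}q_J^2\,(\ell/\delta_{n(J)})^{3/2}\,1_{Z_J}. \]
We integrate against $dx\,dr/\ell$ and use \eqref{eq:logn}, \eqref{eq:qsum}. This gives $\E_{\kappa_1}(F)\le C(T+\mu(\T))\mu(\T)/T^2$, with $C$ independent of $T$.

Choose $T$ so large that this is at most $\eps$, and put $f_1=(1-F)_+$. By the choice of $n_0$ we have $F=0$ at $r=0$, so (b) holds. Since $\ell\to0$ uniformly as $r\to\infty$, for large $r$ we have $F=\frac2T\sum q_J\chi_J$. This function is continuous and at least $2$ on $E$, which proves (c).
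\end{proof}

\subsection{Cutting off the test function}

We now make $f_1$ compactly supported by changing the measure. The following lemma tells us how to space the new corners.

\begin{lemma}\label{lem:erosion}
Let $b\ge0$ be a function on $\T$ which has a zero and Lipschitz constant $\Lambda$, and let $A>0$. Introduce a new parameter $\sigma$ on the circle by $d\sigma=e^{-Ab(x)}dx$, and let $B(\sigma)=b(x)$. Then
\[ H(\sigma,\eta)=\min_{|\sigma'-\sigma|\le\eta}B(\sigma'),\qquad\eta\ge0, \]
is Lipschitz and has compact support. It satisfies $0\le H\le B$ and $H(\cdot,0)=B$, and its Euclidean Dirichlet integral is at most $4\pi\Lambda/A$.
\end{lemma}

\begin{proof}
Only the last assertion needs an argument. The function $e^{-AB}$ has Lipschitz constant $A\Lambda$. Hence so does $e^{-AH}$ in each variable, and $|H_\eta|\le\Lambda e^{AH}$. From $H(\sigma\pm s,\eta+s)\le H(\sigma,\eta)$, $s\ge0$, we get $|H_\sigma|\le-H_\eta$. Therefore
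\[ \iint(H_\sigma^2+H_\eta^2)\,d\eta\,d\sigma\le2\Lambda\iint e^{AH}(-H_\eta)\,d\eta\,d\sigma\le\frac{2\Lambda}A\int e^{AB}d\sigma=\frac{4\pi\Lambda}A.\qedhere \]
\end{proof}

\begin{prop}\label{prop:atoms}
Let $\kappa_0\neq0$ be supported on a thin set $E$, and let $\eps>0$. There is a finitely supported measure $\nu$ of mass $\eps$ such that $\Capa(\kappa_0+\nu)\le C_*\eps$, where $C_*$ is an absolute constant.
\end{prop}

\begin{proof}
Take $W,\kappa_1,f_1,b$ from Lemma \ref{lem:wall}. Let $\Lambda$ be the Lipschitz constant of $b$, and apply Lemma \ref{lem:erosion} with $A$ so large that $4\pi\Lambda/A\le\eps$. Let $R$ be so large that $f_1=b$ for $r\ge R$. We shall increase $R$ below, and then choose a large integer $N$.

Let $\tau$ be the total $\sigma$-length of the circle divided by $N$, and let $x(\xi)$ be the point with parameter $\sigma=\tau\xi$. Then $x'(\xi)=\tau e^{Ab}$. Let $\nu$ consist of the $N$ atoms of mass $\nu_n=\int_{x_n}^{x_{n+1}}W\,dx$ at the points $x_n=x(n)$, and put $\kappa_N=\kappa_0+\nu$. In passing from $\kappa_1$ to $\kappa_N$, mass is moved by at most $C/N$. Hence $\kappa_N\to\kappa_1$ weakly. Since $W$ has a positive lower bound, we also have
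\begin{equation}\label{eq:ellN}
\ell_N(x,r)\le Ce^{-r/2}+C/N,
\end{equation}
with $C$ independent of $N$ and $R$.

Let $O$ be a finite union of closed arcs, disjoint from $E$, whose interior contains $\supp b$. On $O$ put
\[ \varrho=-\log(\tau^2e^{2Ab}W)=2\log N+O(1). \]
The functions $b$ and $\log W$ are Lipschitz on $O$. So for large $N$ the hypotheses of Lemma \ref{lem:corners} hold on each arc of $O$, with $d_n=\tau e^{Ab(x_n)}$ and $C_0=2$. Define
\[ f=\begin{cases}f_1(x,r),&r\le R,\\ b(x),&x\in O,\ R\le r\le\varrho,\\ H(\tau Q(\xi,r-\varrho)),&x=x(\xi)\in O,\ r\ge\varrho,\\ 0,&x\notin O,\ r\ge R.\end{cases} \]
The third expression equals $b$ at $r=\varrho$. By Lemma \ref{lem:Q} and the inequality $0\le H\le B$, it vanishes over every arc $[x_n,x_{n+1}]$ which misses $\supp b$. For large $N$ the remaining arcs are at $\xi$-distance at least $2$ from the ends of $O$. Thus $f$ is admissible.

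We estimate the three parts of $\E_{\kappa_N}(f)$. By Lemma \ref{lem:ell}(c), the part $r\le R$ tends to a limit not exceeding $\eps$ as $N\to\infty$. By \eqref{eq:ellN}, the part $R\le r\le\varrho$ is at most
\[ \Lambda^2\iint_{R\le r\le\varrho}\ell_N\,dx\,dr\le C\Lambda^2\Big(e^{-R/2}+\frac{\log N}N\Big). \]
This is less than $\eps$ if first $R$ and then $N$ are chosen large. By Lemmas \ref{lem:Q} and \ref{lem:corners}, the part $r\ge\varrho$ is at most an absolute constant times the Dirichlet integral of $H$, which is at most $\eps$.
\end{proof}

\begin{corollary}\label{cor:converse}
Let $\mu$ be a non-atomic measure concentrated on a $k$-polar set. There is an entire cone whose curvature measure has non-atomic part equivalent to $\mu$. There is also an entire cone whose curvature measure $\kappa$ is non-atomic, has full support, and satisfies $\mu\ll\kappa$.
\end{corollary}

\begin{proof}
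By Lemma \ref{lem:thin} we can write $\mu=\sum_j\mu_j$, where the $\mu_j$ are the restrictions of $\mu$ to disjoint thin sets. Consider the measures
\[ \kappa=\sum_ja_j\mu_j+\nu,\qquad a_j\in[0,1],\quad\nu(\T)\le1. \]
The sequences $a=(a_j)$ carry the product topology. For the first assertion $\nu$ ranges over the purely atomic measures, with the total variation distance. For the second it ranges over all measures, with the weak topology. In both cases the pairs $(a,\nu)$ form a completely metrizable space, and $\kappa$ depends weakly continuously on $(a,\nu)$.

For $\eps>0$ the set of pairs with $\kappa\neq0$ and $\Capa(\kappa)<\eps$ is open by upper semi-continuity. The pairs with finitely supported $a$ and $\nu$ and with $0<\nu(\T)<1$ are dense, and their measures are supported on thin sets. So the former set is dense by Proposition \ref{prop:atoms}.

Each condition $a_j>0$ is open and dense, and so is the condition that $\nu$ charges a given open arc. In the weak topology the same is true of the condition that all atoms of $\nu$ have mass less than $\eps$. By Baire's theorem there is a measure $\kappa$ with $\Capa(\kappa)=0$, with full support, and with all $a_j>0$. In the second case it can be taken non-atomic.

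Finally, the convex function $v\mapsto\int\exp(\mathrm{Re}(\bar ve^{ix}))\,d\kappa(x)$ is coercive on $\mathbb C$. At its minimizer, the measure $\exp(\mathrm{Re}(\bar ve^{ix}))\,\kappa$ annihilates $e^{ix}$, and hence is the curvature measure of a cone. Its capacity is still zero, so this cone is entire by Proposition \ref{prop:model}.
\end{proof}

This completes the description of the possible curvature. We turn to a condition which guarantees that a given cone is entire.

\section{Approximation by polygons}\label{sec:approx}

In this section we relate the type of $K$ to the numbers $\eps_n(\Omega)$, defined as the infimum of the Hausdorff distances from $\Omega$ to convex polygons with at most $n$ vertices. Series involving $\log\log(1/\eps_n)$ are taken over large $n$, and a term with $\eps_n=0$ is infinite.

By Lemma \ref{lem:ell}(a) we have $\ell\ge ce^{-r}$ for $r\ge0$. Hence, if $r\ge1$ and $\mathcal V\subset\T$ is a finite set, then
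\begin{equation}\label{eq:Lbound}
\ell(\cdot,r)\ge c\dist(\cdot,\mathcal V)\quad\Longrightarrow\quad L(r)\le Cr\,\#\mathcal V.
\end{equation}

\begin{prop}\label{prop:approx}
If $\sum_nn^{-2}\log\log(1/\eps_n(\Omega))=\infty$, then $K$ is entire. If $\eps_n(\Omega)\le\exp(-e^{\lambda n})$ for some $\lambda>0$ and all large $n$, then $U$ has finite order.
\end{prop}

\begin{proof}
Consider a polygon at a small distance $\eps$ from $\Omega$, and let $\mathcal V$ be the set of directions of its vertices. Its gauge differs from $p$ by at most $C\eps$ on the unit circle. If $\delta\le\pi/2$ and $I(x,\delta)$ misses $\mathcal V$, then the expression \eqref{eq:second} vanishes for the polygon, and hence $D(x,\delta)\le C\eps$ for $K$. So there is $c_1>0$ such that $\eps<c_1e^{-r}$ implies $\ell(x,r)\ge\frac12\dist(x,\mathcal V)$.

Let $N(r)$ be the least $n\ge3$ with $r<r_n:=\log(c_1/\eps_n(\Omega))$. By \eqref{eq:Lbound} we have $L(r)\le CrN(r)$ for $r\ge1$. Since $1/N=\sum_{n\ge N}1/(n(n+1))$, we obtain
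\[ C\int_1^\infty\frac{dr}{L(r)}\ge\int_1^\infty\frac{dr}{rN(r)}=\sum_{n\ge3}\frac{\log\max(1,r_n)}{n(n+1)}=\infty. \]
By \eqref{eq:radial} the cone is entire.

Under the second hypothesis $N(r)\le C\log r$ for large $r$. Let $M_R\subset M=\mathbb C$ be the union of the central disc from Proposition \ref{prop:model} and the region $0\le r<R$. For large $R$ it has affine area at most $CR^3$, and by \eqref{eq:radial} the ring $0<r<R$ has modulus at least $c\log\log R$. We may assume that the central disc contains $0$ and $1$. By Teichm\"uller's theorem \cite[Chapter 4]{Ahl}, a ring separating $0,1$ from $z,\infty$ has modulus at most $\frac1{2\pi}\log(16(1+|z|))$. Hence $M_R$ contains the disc of radius $s=(\log R)^{c'}$ about $0$, for some $c'>0$ and all large $R$.

By \eqref{eq:Ubound} the integral of the subharmonic function $|U|^{2/3}$ over this disc is at most $CR^3$. Therefore $\log|U(z)|\le C\log R=Cs^{1/c'}$ for $|z|\le s/2$.
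\end{proof}

Cantor measures show that the first condition cannot be weakened. Let $r_2\ge16$ and $r_{j+1}\ge4r_j$. Generation $2$ consists of four closed arcs of length $e^{-r_2}$, centered at the multiples of $\pi/2$. Each arc of generation $j$ contains two arcs of generation $j+1$, which have length $e^{-r_{j+1}}$ and lie at its two ends. Let $\kappa$ give mass $2^{-j}$ to each of the $2^j$ arcs of generation $j$. By symmetry $\kappa$ is the curvature measure of a cone, which we call the \emph{Cantor cone} of the sequence $(r_j)$.

\begin{lemma}\label{lem:cantor}
The Cantor cone is entire if and only if $\sum_j2^{-j}\log r_j=\infty$.
\end{lemma}

\begin{proof}
The series converges if and only if $\Sigma=\sum_j2^{-j}\log(r_j/r_{j-1})$ does. Let $j\ge4$ and $r_{j-1}\le r\le r_j$. The support of $\kappa$ lies within distance $e^{-r}$ of a set of $2^j$ points, and $\ell\ge\max(ce^{-r},\dist(\cdot,\supp\kappa))$. By \eqref{eq:Lbound} we get $L(r)\le C2^jr$. If $\Sigma=\infty$, the cone is entire by \eqref{eq:radial}.

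Now let $\Sigma<\infty$. Define $\Theta_x(x+v,r)$ to be $0$ for $v\le e^{-r/2}$, to be $1$ for $v\ge e^{-r/4}$, and to be $2+4r^{-1}\log v$ in between. For $x\in\supp\kappa$, the closed interval of radius $e^{-r/2}$ about $x$ has mass at least $2^{-j}\ge e^{-r/2}$. Hence $\ell(x,r)\le2e^{-r/2}$, and $\ell(x+v,r)\le3v$ where $\Theta_x$ is not constant. It follows that $|\nabla\Theta_x|\le C/r$.

At a given point, the $x$ with $\nabla\Theta_x\ne0$ lie in an interval of length $e^{-r/4}\le e^{-r_{j-2}}$. This interval meets at most two arcs of generation $j-2$, so $\int|\nabla\Theta_x|\,d\kappa(x)\le C2^{-j}/r$. The square integral of this function over $r\ge r_3$ is at most
\[ C\sum_j\int_{r_{j-1}}^{r_j}\frac{4^{-j}L(r)}{r^2}\,dr\le C\Sigma. \]
By Lemma \ref{lem:flow} the cone is not entire.
\end{proof}

\begin{corollary}\label{cor:sharp}
Let $\eps_n$ be a non-increasing sequence in $(0,1/e]$ with $\sum n^{-2}\log\log(1/\eps_n)<\infty$. There is a cone which is not entire and satisfies $\eps_n(\Omega)\le\eps_n$ for all large $n$.
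\end{corollary}

\begin{proof}
Take the Cantor cone with $r_j=4^j\log(1/\eps_{2^{j+2}})$. By Cauchy condensation $\sum2^{-j}\log r_j<\infty$, so it is not entire. The boundary of its section is straight over the complement of the arcs of generation $j$. The inscribed polygon whose vertices lie over the $2^{j+1}$ endpoints of these arcs is therefore within distance $Ce^{-r_j}$ of $\Omega$. For large $j$ and $2^{j+1}\le n\le2^{j+2}$ this gives $\eps_n(\Omega)\le Ce^{-r_j}\le\eps_{2^{j+2}}\le\eps_n$.
\end{proof}

We now have all the ingredients for the main theorems.

\section{Results}\label{sec:results}

The first theorem is the general criterion.

\begin{theorem}\label{thm:crit}
Let $K\subset\R^3$ be a cone with curvature measure $\kappa$, and define $\ell(x,r)>0$ by $\int_\R(\ell-|y-x|)_+\,d\kappa(y)=e^{-r}$. The cubic differential of $K$ is defined on $\mathbb C$ if and only if
\[ \inf_f\int_0^\infty\!\!\int_\T\big(\ell f_x^2+\ell^{-1}f_r^2\big)\,dx\,dr=0, \]
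where $f$ runs through the compactly supported Lipschitz functions with $f(\cdot,0)=1$. The sections of entire cones form a dense $G_\delta$ set, in the Hausdorff metric, among the bounded open convex sets containing the origin.
\end{theorem}

\begin{proof}
The criterion is Proposition \ref{prop:model}. The measure $\kappa$ depends weakly continuously on $\Omega$, the capacity is upper semi-continuous, and it vanishes for polygons.
\end{proof}

The second theorem determines the curvature which an entire function can produce. Recall that $k(t)=\log(1/t)/\log\log(1/t)$ for small $t$.

\begin{theorem}\label{thm:curv}
The curvature measure of every entire cone is concentrated on a $k$-polar set. For a non-atomic measure $\mu$ on $\T$ the following are equivalent:
\begin{itemize}
\item[(i)] $\mu$ is concentrated on a $k$-polar set;
\item[(ii)] $\mu$ has the same null sets as the non-atomic part of the curvature measure of some entire cone;
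\item[(iii)] $\mu$ is absolutely continuous with respect to the curvature measure of some entire cone whose section is strictly convex and has $C^1$ boundary.
\end{itemize}
\end{theorem}

\begin{proof}
Propositions \ref{prop:model} and \ref{prop:necessary} give the first assertion, and hence show that each of (ii), (iii) implies (i). The converse implications are Corollary \ref{cor:converse}.
\end{proof}

\begin{corollary}\label{cor:smooth}
Let $\Omega$ be the section of an entire cone.
\begin{itemize}
\item[(a)] Both the curvature measure and the surface area measure of $\Omega$ are concentrated on sets of zero logarithmic capacity, and hence of Hausdorff dimension zero.
\item[(b)] Suppose that along an arc of $\partial\Omega$ the direction of the tangent has a modulus of continuity $\omega$ with
\[ \int_0\frac{\omega(t)}{t\log\log(1/t)}\,dt<\infty. \]
Then this arc is a straight segment.
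\end{itemize}
\end{corollary}

\begin{proof}
Since $k(t)\le C+\log(1/t)$ on $(0,\pi]$, a $k$-polar set has zero logarithmic capacity. Up to a half-turn, the surface area measure of $\Omega$ is the curvature measure of $K^*$, which is also entire. This proves (a).

In (b) we have $\kappa(I(x,t))\le C\omega(Ct)$ for $x$ in the interior of the arc and small $t$. Since $|k'(t)|\le1/(t\log\log(1/t))$ for small $t$, the potential $k*\kappa$ is finite at these points. By Proposition \ref{prop:necessary} they form a $\kappa$-null set.
\end{proof}

The third theorem extends the conformal part of the result of Dumas and Wolf from polygons to their sufficiently fast limits. It combines Proposition \ref{prop:approx} and Corollary \ref{cor:sharp}.

\begin{theorem}\label{thm:approx}
Let $\eps_n$ be a non-increasing sequence in $(0,1/e]$. Every cone whose section satisfies $\eps_n(\Omega)\le\eps_n$ for all large $n$ is entire if and only if
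\[ \sum_n\frac{\log\log(1/\eps_n)}{n^2}=\infty. \]
If $\eps_n=\exp(-e^{\lambda n})$ with $\lambda>0$, then the cubic differentials of these cones have finite order.
\end{theorem}

The condition of Theorem \ref{thm:curv} is not sufficient for a given cone to be entire, even if the curvature is purely atomic and the corners accumulate at a single ray. The last theorem, which restates Proposition \ref{prop:weld} and Corollary \ref{cor:power}, shows that this case already contains the type problem for weldings.

\begin{theorem}\label{thm:weld}
Let $(y_n)$ satisfy \eqref{eq:gaps}. The closed convex conic hull of the vectors $(y_n^2,y_n,1)$, $n\in\mathbb Z$, is entire if and only if the welding of two half-planes by the piecewise linear map $n\mapsto y_n$ is parabolic. If $y_n=n^\alpha$ and $y_{-n}=-n^\beta$ for $n\ge0$, with $\alpha,\beta>0$, this happens exactly for $\alpha=\beta$.
\end{theorem}

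For $\alpha=\beta=1$ this is the self-associated cone with $U=e^z$ from \cite{Hil}. An arbitrarily small change of one of the two exponents turns its plane into a disc.

\section{Open problems}\label{sec:open}

Theorem \ref{thm:curv} is sharp for measure classes, but we do not know whether Corollary \ref{cor:smooth}(b) is sharp for moduli of continuity. By Lemma \ref{lem:cantor}, the Cantor cone with $\log r_j=2^j$ is entire, and its tangent has modulus of continuity $C/\log\log(1/t)$.

\medskip

\emph{Problem 1:} Which moduli of continuity can the tangent of an entire cone have? Is $(\log(1/t))^{-\gamma}$ possible for some $\gamma\in(0,1)$?

\medskip

The Baire argument in Section \ref{sec:construction} changes the density of the prescribed measure.

\medskip

\emph{Problem 2:} Can the non-atomic part of the curvature in Theorem \ref{thm:curv}(ii) be made equal to $\mu$?

\medskip

Our model is accurate only up to bounded distortion, so it does not detect the exact order of $U$.

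\medskip

\emph{Problem 3:} Describe the cones which correspond to entire functions of a given finite order.

\end{document}
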